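\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,textwidth=5.8in,textheight=9in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\V}{\mathsf V}
\newcommand{\vr}{\mathsf r}
\newcommand{\vc}{\mathsf c}
\newcommand{\vp}{\mathsf p}
\newcommand{\vi}{\mathsf i}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ot}{\widetilde O}
\title{Infinite Energy Cascades for the Cubic Schr\"odinger\\
Equation on Almost Every Flat Two-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
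\begin{document}
\maketitle

\begin{abstract}
We prove that on almost every flat two-dimensional torus the defocusing cubic Schr\"odinger equation has solutions whose $H^s$ norm tends to infinity. Here $s$ is any sufficiently large integer, and the initial datum can be arbitrarily small in $H^s$. This answers Bourgain's question on unbounded Sobolev orbits for tori that have no nontrivial cubic resonance, and on which most small solutions are stable for long polynomial times. Energy moves along approximately right triangles of frequencies of size $N$, whose phases are larger than $N^{1/2}$. Each phase is cancelled by three modes of intermediate frequency in a one-dimensional background, together with a small change of its actions. A filtered normal form removes the competing interactions, and a stability estimate on a half-line joins infinitely many transfers in one solution.
\end{abstract}

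\section{Introduction}
We construct solutions of the defocusing cubic Schr\"odinger equation
\[
 i\partial_tu=-\Delta u+|u|^2u
\]
with $\|u(t)\|_{H^s}\to\infty$ as $t\to+\infty$, on almost every flat torus of dimension two. Mass and energy control the $H^1$ norm, so this growth measures a transfer of energy to ever higher Fourier modes. Bourgain \cite{Bourgain} asked whether it can occur on a torus.

A generic flat torus is an unfavourable place for such a transfer. Its frequency lattice contains no right angle. Every cubic resonance is therefore trivial, and the resonant system conserves each Fourier action. Several theorems confirm that irrationality inhibits the cascade. On irrational rectangular tori, Staffilani and Wilson \cite{SW} bound the energy leaving a Fourier box on the first nonlinear time scale; see also \cite{HPSW}. Xie \cite{Xie}, whose paper is our starting point, refines this bound to a geometric hierarchy of layer energies and leaves longer times open. On Diophantine non-rectangular tori, Bernier and Camps \cite{BC} prove stability of most small, highly regular solutions for long polynomial times. These results do not decide whether irrationality prevents an infinite cascade or only delays it.

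In the other direction, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtain any prescribed finite growth on the square torus. Giuliani and Guardia \cite{GG} use rational approximation and quasi-resonances to obtain growth by any finite factor on almost every rectangular torus. In both results the datum depends on the prescribed growth.

The closest earlier work is by Chen \cite{Chen}, who recently solved Bourgain's problem on the square torus for every $s>1$ and has announced a smooth example \cite{ChenNote}. We take the overall design from these papers. Each transfer converges to a one-dimensional finite-gap solution. It runs along triangles of frequencies, each driven by its own harmonic of that solution, and successive transfers are joined by using exponential decay. Chen's construction starts from exact right triangles in $\Z^2$ and from the integrality of all linear phases.

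Our contribution is to construct the cascade when neither is available. The one-dimensional limit fixes a lattice direction. Triangles of size $N$ in a prescribed position relative to that direction then have phases of order about $N^{1/2}$ at best, with uncontrolled fractional parts. We cancel the integer part of each phase with three auxiliary modes, given by an integer point on a quadric, and the fractional part with low actions. The resulting couplings are much weaker than the unwanted interactions. We show that the unwanted interactions either are nonresonant or conserve a suitable norm.

Section~\ref{sec:main} states the theorem and the proposition describing one transfer. Section~\ref{sec:freq} chooses the frequencies, and Section~\ref{sec:nf} constructs the normal form. Section~\ref{sec:transfer} passes to exact solutions, and Section~\ref{sec:scope} records the limits of the result. The appendices treat the model system, the one-dimensional expansions and the conserved weight.

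\section{Problem and main theorem}\label{sec:main}
\subsection{Equation and Fourier notation}
For $\alpha\in\R$ and $\beta>0$ put $\Lambda=\Z(1,0)+\Z(\alpha,\beta)$. We work on the flat torus with characters $e^{ik\cdot(x,y)}$, $k=(k_x,k_y)\in\Lambda$, and normalized measure. Every flat two-torus has this form after a rotation and a dilation. The equation is globally well posed in $H^s$ for $s\ge2$. For integer $s$,
\begin{equation}\label{eq:poly}
 \|u(t)\|_{H^s}\le C(1+|t|)^C,
\end{equation}
uniformly for data in a bounded subset of $H^s$ \cite[Theorem~1.1]{PTV}.

Multiplication by $\exp(2it\|u\|_{L^2}^2)$ changes no norm and gives
\begin{equation}\label{eq:nls}
 i\partial_tu=-\Delta u+\cN(u),\qquad \cN(u)=|u|^2u-2\|u\|_{L^2}^2u,
\end{equation}
with Hamiltonian $H=\int(|\nabla u|^2+\frac12|u|^4)-\|u\|_{L^2}^4$. We use \eqref{eq:nls} from now on.

\subsection{Axial solutions}
Identify $\Z$ with $\Z(1,0)$. As in \cite{Chen}, these frequencies and the functions of $x$ alone are called \emph{axial}. The other frequencies are \emph{transverse}, and $w$ denotes the transverse part of $u$.

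Axial functions solve the integrable equation on the circle. We use its Birkhoff coordinates in the following form \cite{GK,Maspero}. There is a real analytic symplectic diffeomorphism
\[
 \Psi(z)=\sum_jz_je^{ijx}+O(\|z\|_{\ell^1}^3)
\]
from a ball $\|z\|_{\ell^1(\Z)}<r_*$ onto a neighbourhood of zero in the Wiener algebra. It preserves the mass, commutes with translations and phase rotations, and turns $H$ into a function $H_{\rm ax}$ of the actions $I_j=|z_j|^2$.

We decrease $r_*$ when needed. By analyticity on $\ell^1$, the Taylor tensors of degree $d$ of $\Psi^{\pm1}$ have entries bounded by $C^d$. They conserve momentum. Young's inequality therefore shows that $\Psi^{\pm1}$ are smooth in each Sobolev norm and that $\|\Psi(z)\|_{H^s}\asymp_s\|z\|_{h^s}$.

The frequencies are $\omega_j=j^2+\chi_j(I)$. The $\chi_j$ are uniformly bounded analytic functions of $z$, and $\chi_j=-I_j+O(|I|^2)$. Indeed, write the parts of $\Psi$ and $\cN(\Psi)$ that rotate like $z_j$ as $z_j\psi_j(I)e^{ijx}$ and $z_jn_j(I)e^{ijx}$. Then $\chi_j=n_j/\psi_j$, and $\psi_j$ is close to one.

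An \emph{axial torus} is a set $\Psi(\{|z_j|^2=I_j\text{ for all }j\})$ with $I$ finitely supported. On it we write $z_j=\sqrt{I_j}e^{-i\theta_j}$, so that $\dot\theta_j=\omega_j$.

\subsection{Main theorem}
\begin{theorem}[Infinite cascade]\label{thm:main}
There are an absolute constant $s_0$ and a set $\mathcal G\subset\R\times(0,\infty)$ of full Lebesgue measure with the following property. For $(\alpha,\beta)\in\mathcal G$, every integer $s\ge s_0$ and every $\epsilon>0$, there is a solution with
\[
 \|u(0)\|_{H^s}\le\epsilon,\qquad \lim_{t\to+\infty}\|u(t)\|_{H^s}=\infty .
\]
More generally, $u(0)$ can be chosen within $\epsilon$ in $H^s$ of any point of any axial torus.
\end{theorem}
Restricting the frequencies to a sublattice of rank two gives small data with the same growth on almost every flat torus of any dimension $d\ge2$.

The theorem follows by iterating the next statement.

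\begin{proposition}[One transfer]\label{prop:one}
Let $(\alpha,\beta)\in\mathcal G$, $s\ge s_0$, and let $\Z\subset Y_0\subset\Lambda$ be a lattice of rank two. Let $q_0$ be a point of an axial torus $\cT_0$, and let $\epsilon,K>0$. There are a lattice $\Z\subset Y\subset Y_0$ of rank two, an axial torus $\cT$, a solution $Q$ on $\cT$, a solution $U$ with frequencies in $Y$, and constants $\kappa,\eta_0,C>0$ such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $\|U(0)-q_0\|_{H^s}\le\epsilon$. The torus $\cT$ and all $U(t)$, $t\ge0$, lie within $\epsilon$ of $\cT_0$ in $H^2$.
\item $\|q\|_{H^s}>K$ on $\cT$, and $\|U(t)-Q(t)\|_{H^s}\le Ce^{-3\kappa t}$ for $t\ge0$.
\item Let $t_*\ge0$, and let $q(t)$ be a $C^1$ curve in $\cT$ whose angular velocity differs from that of $Q$ by at most $\eta_0$. For frequencies in $Y$, the equation
\[
 i\partial_tv+\Delta v-D\cN(q(t))v=f,\qquad t\ge t_*,
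\]
has a real-linear solution operator $f\mapsto v$ of norm at most $C$ for both norms $\sup_te^{2\kappa t}\|\cdot\|_{H^2}$ and $\sup_te^{\kappa t}\|\cdot\|_{H^s}$.
\end{enumerate}
\end{proposition}

The choices in its proof are made in this order: an integer $J$, a background $I^0$, a finite network, and a large integer $N$. Implicit constants may depend on everything chosen before $N$. The notation $\Ot$ allows powers of $\log N$. In a factor $N^{C_0}$ the exponent $C_0$ is absolute, and $s_0$ is large compared with it.

\section{Choice of frequencies}\label{sec:freq}
\subsection{The model system}
A \emph{triad} is a triple $(v_1,v_2;v_3)$ of plane vectors with $v_1+v_2=v_3$ and $v_1\perp v_2$. Write $v=(x_v,y_v)$ and $v_i=(x_i,y_i)$.

Fix $J$ and angles $\vartheta_0$ and $\vartheta_j^\pm$, $1\le j\le J$. Let $\vr_0=(1,0)$, let $\vc_0^+$ be its orthogonal projection on the line of angle $\vartheta_0$, and put $\vc_0^-=\vr_0-\vc_0^+$. For each sign, which we omit, let $\vc_j$ be the projection of $\vc_{j-1}$ on the line of angle $\vartheta_j$, and set
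\[
 \vp_j=\vc_{j-1}-\vc_j,\qquad \vr_j=(|\vp_j|^2/x_{\vp_j},0),\qquad \vi_j=\vr_j-\vp_j .
\]
These vertices form the network $\V$. The horizontal vertices $\vr_0,\vr_j^\pm$ are its \emph{roots}. It has $L=4J+1$ triads,
\[
 (\vc_0^+,\vc_0^-;\vr_0),\qquad(\vc_j,\vp_j;\vc_{j-1}),\qquad(\vp_j,\vi_j;\vr_j).
\]
Number them by $l=1,\dots,L$ in the order of construction. Each has one \emph{old} vertex, respectively $\vr_0$, $\vc_{j-1}$ and $\vp_j$, and two new ones. Consequently a combination of the vectors $e_{v_1}+e_{v_2}-e_{v_3}\in\Z^\V$ that involves at least two triads has at least four nonzero entries.

The model system $X'=F(X)$ on $\mathbb C^\V$ is the sum over the triads of
\begin{equation}\label{eq:model}
 X_{v_1}'=-g_lX_{v_3}\overline{X_{v_2}},\qquad
 X_{v_2}'=-g_lX_{v_3}\overline{X_{v_1}},\qquad
 X_{v_3}'=g_lX_{v_1}X_{v_2}.
\end{equation}
The \emph{reference angles} are $\vartheta_0=\pi/4$ and $\vartheta_j^\pm=\pm\pi/4+J^{-1/3}\mathbf 1_{j\text{ odd}}$.

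\begin{lemma}[Model orbit]\label{lem:model}
For large $J$ there are $g_l>0$ and a solution $X^*(\tau)$, $\tau\ge0$, converging exponentially to an equilibrium $X^\infty$ that is positive on the roots and zero elsewhere. For $s\ge20$ and angles near the reference angles,
\begin{equation}\label{eq:gain}
 \Bigl(\sum_v|v|^{2s}|X^*_v(0)|^2\Bigr)^{1/2}\le C_sJ^{-2}|\vr_0|^sX^\infty_{\vr_0}.
\end{equation}
\end{lemma}

For the $l$th triad put $\sigma_l=x_2-x_1$ if its old vertex is $v_3$, and $\sigma_l=-x_1$ if it is $v_1$. Put also
\[
 \xi_l=x_1y_2+x_2y_1,\qquad \gamma_l=x_1x_2/\sigma_l^2 .
\]

\begin{lemma}[General position]\label{lem:gp}
Given $J$ and $M$, there are angles arbitrarily near the reference angles for which $\V\subset\mathbb Q^2$ and the following hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item The $x_v$ are distinct and nonzero, and $y_v\ne0$ unless $v$ is a root.
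\item If $m\in\Z^\V$, $|m|_1\le3$ and $|\sum m_vv|^2=\sum m_v|v|^2$, then $m$ equals $0$ or some $e_v$ modulo the vectors $e_{v_1}+e_{v_2}-e_{v_3}$.
\item In complex notation, $|v^2-4v_1v_2|\ne|v|^2$ for every triad and every vertex $v\ne v_3$.
\item The $\xi_l$ satisfy no nontrivial integer relation with coefficients bounded by $M$. No $\gamma_l$ is a ratio of integers bounded by $M$.
\end{enumerate}
\end{lemma}
Both lemmas are proved in Appendix~\ref{app:model}. After a dilation we have $\V\subset\Z^2$. This preserves \eqref{eq:gain} and (a)--(d).

\subsection{The background}
Fix $J$ large. Let $S\subset\Z$ be a finite set containing $\{0,1,\dots,L\}$ and the support of the actions of $\cT_0$. For positive actions $I$ on $S$, let $q(I,\theta,x)$ parametrize the axial torus, and put $V=2|q|^2-2\|q\|_{L^2}^2$.

\begin{lemma}[Frequency shifts]\label{lem:shift}
Near a point where $I\mapsto(\omega_j)_{j\in S}$ is a local diffeomorphism, one has, uniformly in a complex neighbourhood,
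\[
 \chi_j(I)=\cK(I)j^{-2}+O(|j|^{-3})\qquad(|j|\to\infty).
\]
The function $\cK$ is analytic for all small actions on $S$, and $\cK=-\frac12\sum I_j^2+O(|I|^3)$.
\end{lemma}
The proof is in Appendix~\ref{app:axial}. At such a point use $(\omega_j)_{j\in S}$ as coordinates, and put $\partial=\sum_{j\in S}\partial_{\omega_j}$. We choose $I^0$ arbitrarily close to the actions of $\cT_0$ so that these coordinates exist at $I^0$ and
\begin{equation}\label{eq:generic}
 \partial\cK\ne0,\qquad \partial\chi_j\ne1\quad(j\notin S),\qquad V_l\ne0\quad(1\le l\le L).
\end{equation}
Here $V_l$ is the coefficient of $e^{-i(\theta_l-\theta_0)}e^{ilx}$ in $V$. This choice is possible by analyticity. Near $I=0$ we have $D\omega=-\mathrm{Id}+O(|I|)$, $\partial\cK=\sum I_j+O(|I|^2)$, $\partial\chi_j=O(|I|)$ and $V_l=2\sqrt{I_0I_l}(1+O(|I|))$. By Lemma~\ref{lem:shift}, only finitely many $j$ need to be checked locally.

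Call $\omega_j$, $j\in S\setminus\{1,\dots,L\}$, the \emph{free} coordinates, and complete them by $\nu_l=\omega_l-\omega_0$. We may assume that the numbers $\nu_l^0=\nu_l(I^0)$ are rational. Fix a cube of small rational half-side $r_0$ about $I^0$ in these coordinates, on which \eqref{eq:generic} holds uniformly.

Now choose the network by Lemma~\ref{lem:gp}, with $M$ large in terms of $J$ and $r_0$. By (d) and Weyl's criterion, the curve $(\xi_lE_1)_l$, $E_1\in\R$, is $r_0/8$-dense in $(\R/\Z)^L$. Hence there is a nonempty, open, $\Z^2$-periodic set $\mathcal O$ of all $E=(E_1,E_2)$ for which
\begin{equation}\label{eq:round}
 \bigl|x_1x_2E_2+\xi_lE_1+\tfrac12(\nu_l^0+l^2)-D_l\bigr|<r_0/4\qquad(1\le l\le L)
\end{equation}
holds with some integers $D_l$.

\subsection{Active and auxiliary modes}
Write $Y_0=\Z+\Z n_0(\alpha,\beta)$. For integers $n\in n_0\Z$, $n'$ and $N$, with $n,N>0$, put
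\[
 \varepsilon=n\alpha-n',\quad R=n\beta,\quad Y=\Z+\Z(\varepsilon,R),\quad E_1=N\varepsilon,\quad E_2=N^2-R^2 .
\]
We call $(n,n',N)$ \emph{admissible} if $E\in\mathcal O$ and
\begin{equation}\label{eq:size}
 N^{0.51}<E_1<2N^{0.51},\qquad N^{0.52}<E_2<2N^{0.52}.
\end{equation}
The \emph{active} frequencies are
\[
 k_v=(x_vN+\delta_v+y_v\varepsilon,\ y_vR)\in Y\qquad(v\in\V).
\]
The integer shifts $\delta_v$ are defined triad by triad, starting from $\delta_{\vr_0}=0$, by
\[
 \delta_{v_1}=\delta_{v_3}+x_2u_l,\qquad \delta_{v_2}=\delta_{v_3}-x_1u_l .
\]
The integers $u_l=O(N^{0.3})$ are chosen below. Abbreviate $k_{v_i}$ by $k_i$. Then $k_1+k_2-k_3=(p_l,0)$ with $p_l=\delta_{\rm old}+\sigma_lu_l$. Since $y_1y_2=-x_1x_2$,
\begin{equation}\label{eq:phase}
\begin{aligned}
 |k_1|^2+|k_2|^2-|k_3|^2-p_l^2&=-2(k_3-k_1)\cdot(k_3-k_2)\\
 &=2x_1x_2(u_l^2-E_2)-2\xi_lE_1+o(1).
\end{aligned}
\end{equation}

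Fix rational exponents $0.27<\mathsf e_1<\mathsf e_1'<\dots<\mathsf e_L<\mathsf e_L'<0.3$, each exceeding $0.27$ by ten times as much as the preceding one. We solve in integers
\begin{equation}\label{eq:quadric}
 x_1x_2u_l^2+lp_l+A_lB_l=D_l,\qquad |A_l|\asymp N^{\mathsf e_l},\quad|B_l|\asymp N^{\mathsf e_l'},\quad u_l^2\asymp|A_lB_l| .
\end{equation}
To do so put $f(u)=x_1x_2u^2+l(\delta_{\rm old}+\sigma_lu)-D_l$. By \eqref{eq:round} and \eqref{eq:size}, $f$ has a real root $u_*\asymp N^{0.26}$. Take $u'=\lceil u_*\rceil+1$ and $A'=f(u')$, so that $|A'|\asymp N^{0.26}$. For integers $M_1,M_2$ set
\[
 u''=u'+M_1A',\quad A_l=f(u'')/A',\quad u_l=u''+M_2A_l,\quad B_l=-f(u_l)/A_l .
\]
Both quotients are integers. If $M_1$ and $M_2$ are positive powers of $N$, then $|A_l|\asymp M_1^2|A'|$ and $|B_l|\asymp M_2^2|A_l|$. This gives \eqref{eq:quadric}.

The \emph{auxiliary} frequencies of the triad are the integers
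\[
 a_l=p_l-l-A_l,\qquad b_l=a_l-B_l,\qquad c_l=b_l+A_l .
\]
They satisfy $a_l=(1+o(1))\sigma_lu_l$ and
\begin{equation}\label{eq:abc}
 a_l+c_l-b_l=p_l-l,\qquad a_l^2+c_l^2-b_l^2=(p_l-l)^2-2A_lB_l .
\end{equation}
For an integer vector $m$ supported on axial frequencies put
\[
 P(m)=\sum m_jj,\qquad G(m)=\sum m_jj^2-P(m)^2 .
\]

\begin{lemma}[Separation of auxiliary modes]\label{lem:aux}
Let $m\ne0$ be supported on the auxiliary frequencies.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item If $|m|_1$ is bounded in terms of $J$, then either $m=e_j$ for some $j$, or $|G(m)|\ge N^{0.53}$.
\item If $|m|_1=\Ot(1)$, then $\sum m_j\nabla\chi_j=c\,(\nabla\cK+o(1))$ on the cube, with a constant $|c|\ge N^{-0.63}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a triple $a,b,c$ put $m_*=m_b+m_c$. Each of the scales $|A_1|,|a_1|,|B_1|,|A_2|,\dots$ exceeds the preceding one by a power of $N$. In particular $|P(m)|\gtrsim|A_1|$ for bounded $m\neq0$.

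(a) Take the last triple on which $m\ne0$. Let $m'$ be the part of $m$ on earlier triples, and put $P'=P(m')$. If $m_*\notin\{0,1\}$, then $|G|\asymp B^2$.

Suppose $m_*=1$. If $m_a\ne0$, then $|G|\asymp|aB|$. If $m_a=0$, then
\[
 G=-2bP'+(m_c-m_c^2)A^2+o(A^2).
\]
Since $|BA_1|\gg A^2$, we get $|G|\gtrsim A^2$ unless $m=e_b$ or $m=e_c$.

Suppose $m_*=0$. By \eqref{eq:quadric}, $Ab=(\gamma_l+o(1))a^2$, so
\[
 G=(2\gamma_lm_c+m_a-m_a^2+o(1))a^2 .
\]
By Lemma~\ref{lem:gp}(d), $|G|\asymp a^2$ unless $m_c=0$ and $m_a=1$. In that case either $m=e_a$, or $|G|=|G(m')-2aP'|\gtrsim|aA_1|$.

(b) Take the first triple on which $m\ne0$. The sum $c=\sum m_jj^{-2}$ has size at least of order $a^{-2}$ if $m_a\ne0$, of order $B^{-2}$ if $m_a=0\ne m_*$, and of order $|A/B^3|$ otherwise. In each case the later triples and the errors in Lemma~\ref{lem:shift} are smaller by a power of $N$. Finally $|A/B^3|\gg N^{-0.63}$.
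\end{proof}

The next lemma defines $\mathcal G$. It is the only place where tori are excluded.

\begin{lemma}[Good scales]\label{lem:scales}
For almost every $(\alpha,\beta)$, and for all choices of the discrete data above, there are admissible triples with $N\to\infty$ that have the following property. If $v\in\V$, $k,k'\in Y$ and $k+k'=k_v+(p_l,0)$, then
\begin{equation}\label{eq:six}
 \bigl||k|^2+|k'|^2-|k_v|^2-|k_1|^2-|k_2|^2+|k_3|^2\bigr|\ge N^{-1/2},
\end{equation}
unless $v=v_3$ and $\{k,k'\}=\{k_1,k_2\}$ in the $l$th triad.
\end{lemma}
\begin{proof}
The discrete data form a countable set, so we fix them. For almost every $(\alpha,\beta)$, the first $T$ multiples of $n_0(\alpha,\beta)$ have discrepancy $O(T^{-0.99})$ modulo $\Z^2$ \cite{Schmidt}. For $n\in[T,1.01T]$, conditions \eqref{eq:size} hold if $n(\alpha,\beta)$ falls in a certain box of area $\asymp T^{-0.97}$. Thus they hold, with a fixed relative margin, for triples with $N\to\infty$.

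Fix such a triple and let $(\alpha,\beta)$ vary in the square of side $N^{-3/2}$ about the given point. Conditions \eqref{eq:size} persist. The map $(\alpha,\beta)\mapsto E$ has asymptotically constant Jacobian, and its image is a rectangle with sides $\asymp N^{1/2}$. So $E\in\mathcal O$ on a fixed proportion of the square.

Restrict $E$ to a unit square, and fix one of the boundedly many possible values of $(D_l)$ there. All integers in the construction are then fixed. Let $D$ be the quantity inside the modulus in \eqref{eq:six}. Only $O(1)$ pairs $k,k'$, labelled by their coordinates in $Y$, can have $|D|\le1$: their rows are bounded, and $D$ is a quadratic polynomial in $k_x$ with leading coefficient two. Write $k=(xN,yR)$ and $k'=(x'N,y'R)$. Then
\[
 \partial_{E_1}D=2(\xi_l-xy'-x'y)+o(1),\qquad \partial_{E_2}D=2(yy'-y_1y_2).
\]
Suppose this gradient tends to zero along a sequence. The limits $z=x+iy$ and $z'=x'+iy'$ are orthogonal, and they satisfy $z+z'=v$ and $zz'=v_1v_2$. Hence $|v^2-4v_1v_2|=|z-z'|^2=|v|^2$. Lemma~\ref{lem:gp}(c) gives $v=v_3$, and so $\{z,z'\}=\{v_1,v_2\}$. Up to order, $k=k_1+(d,0)$ with an integer $d=o(N)$. Then $D=2d(k_{1,x}-k_{2,x}+d)$ is bounded only if $d=0$, which is the excepted case.

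In all other cases the gradient is bounded below, so \eqref{eq:six} fails on a set of area $O(N^{-1/2})$ in the unit square. Therefore, for each $N_0$, the set of tori having a good triple with $N\ge N_0$ has positive upper density at almost every point. By the Lebesgue density theorem it has full measure.
\end{proof}

\subsection{Small divisors}
On functions with frequencies in $Y$, use $(I_j,\theta_j)$ for $j\in S$ and complex variables $\zeta_k$ for $k\in Y\setminus S$. The variable $\zeta_k$ is the Birkhoff coordinate of the axial part if $k$ is axial, and the Fourier coefficient otherwise. Frequencies in $Y\setminus S$ that are neither active nor auxiliary are \emph{passive}.

A monomial is a product of a function of $I$, a harmonic $e^{-i\sum_Sm_j\theta_j}$, and finitely many factors $\zeta_k,\bar\zeta_k$, its \emph{legs}. Its degree is the number of legs. For $k\notin S$, let $m_k$ be the number of factors $\zeta_k$ minus the number of factors $\bar\zeta_k$. This defines its \emph{exponent} $m\in\Z^Y$. All our monomials satisfy $\sum m_k=0$ and $\sum m_kk=0$. Put
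\[
 \Omega(m)=\sum_km_k|k|^2,\qquad \Delta(m)=\Omega(m)+\sum_{j\in\Z,\ |j|\le N^{0.31}}m_j\chi_j(I).
\]
The interactions that we keep have exponents
\[
 d_l=e_{k_1}+e_{k_2}-e_{k_3}-h_l,\qquad h_l=e_l-e_0+e_{a_l}+e_{c_l}-e_{b_l}.
\]
By \eqref{eq:phase}--\eqref{eq:abc}, $\Omega(d_l)=O(1)$ and
\[
 \Delta(d_l)=2(D_l-x_1x_2E_2-\xi_lE_1)-l^2-\nu_l+o(1).
\]
The last term has gradient $O(N^{-1/2})$ in $I$. By \eqref{eq:round}, the equations $\Delta(d_l)=0$ define a graph $\mathcal M$ over the free coordinates in our cube, with slope $O(N^{-1/2})$.

A monomial is \emph{slow} if its degree is at most $20$, $\sum_S|m_j|\le\log^2N$ and $|\Omega(m)|\le N^{0.2}$. It has \emph{type I} if it has at most three active legs and at most one passive leg. It has \emph{type II} if it has exactly one active leg and two passive legs, the latter being both conjugated or both unconjugated.

\begin{lemma}[Filtered phase gap]\label{lem:gap}
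There is $I^1\in\mathcal M$ at which the following hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item A slow monomial of type I has exponent $0$ or $\pm d_l$, or satisfies $|\Delta(m)|\ge N^{-0.7}$. Its passive leg, if any, is axial and of size $\Ot(1)$.
\item A slow monomial of type II has at least nine auxiliary legs, or satisfies $|\Delta(m)|\ge N^{-0.7}$. Both its passive legs have $|k_x|\ge N^{0.97}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $m$ \emph{transversal} if the derivative of $\Delta(m)|_{\mathcal M}$ in some constant direction of the free coordinates is everywhere $\gtrsim N^{-0.63}$. The set where $|\Delta(m)|<N^{-0.7}$ then has measure $O(N^{-0.07})$. Only $\Ot(1)$ slow exponents of the two types can have $|\Delta|\le1$ on $\mathcal M$. Indeed, momentum determines one passive leg, and a second is determined up to $\Ot(1)$ choices by a quadratic inequality. We may therefore exclude the bad sets of all transversal exponents.

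Suppose that $m$ has no passive axial entry at $|j|\le N^{0.31}$. Put $\tilde m=m+\sum_lm_ld_l$. This vector vanishes at $1,\dots,L$, and $\Delta(\tilde m)=\Delta(m)$ on $\mathcal M$. If $\tilde m_j\ne0$ for some $j\in S$, then $m$ is transversal in the direction $\omega_j$. If $\tilde m$ vanishes on $S$ but not on the auxiliary frequencies, then $m$ is transversal by Lemma~\ref{lem:aux}(b) and $\partial\cK\ne0$.

\emph{Type I.} Conjugate if necessary so that the passive leg, if present, is $\bar\zeta_k$. Since $k_v=Nv+O(N^{0.3})$, the active part of $m$ satisfies the hypothesis of Lemma~\ref{lem:gp}(b). After subtracting a combination of the $d_l$, bounded in terms of $J$, we get a vector $m'$ with active part $0$ or $e_{k_v}$, and with $\Omega(m')=O(N^{0.2})$.

In the second case momentum requires a passive leg $k=k_v+(P,0)$, $P\in\Z$. Then $\Omega(m')=-2k_{v,x}P+O(N^{0.61})$ gives $k=k_v$, which is not passive. So the active part of $m'$ vanishes.

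Let $m''$ be its auxiliary part. Momentum gives $G(m'')=O(N^{0.31})$, so $m''=0$ or $m''=e_j$ by Lemma~\ref{lem:aux}(a). If $m''=e_j$, there is a passive leg $k=j+\Ot(1)$, and $\Omega(m')=j^2-k^2+\Ot(1)$. This forces $k=j$, again impossible. Thus $m''=0$.

If there is a passive leg, it is now axial and $\Ot(1)$, and $\sum_Sm'_j=1$. Hence $m$ is transversal, because $\partial\chi_k\ne1$. If there is none and $m'\ne0$, then $m$ is transversal by the second paragraph. If $m'=0$, then $m$ is a combination of the $d_l$ with at most three active legs, so it is $0$ or $\pm d_l$.

\emph{Type II.} Up to conjugation, smallness of $\Omega$ gives $m=e_{k_v}+h-e_k-e_{k'}$, with $h$ supported on $S$ and the auxiliary frequencies. Also $k,k'=O(N)$ and $k\cdot k'=O(N^{1.31})$.

Suppose that $|k_x|<N^{0.97}$, and write $k_y=yR$. Then $y(y_v-y)=0$, and
\[
 \Omega(m)=G(h)-2(P(h)-k_x)(k_{v,x}-k_x).
\]
Since $P(h)-k_x\in\Z-y\varepsilon$, this forces $P(h)-k_x=-y\varepsilon$. If $y=0$, then $k'=k_v$, which is not passive. If $y=y_v\ne0$, then
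\[
 \Omega(m)=G(h)+2x_vy_vE_1+o(1).
\]
By Lemma~\ref{lem:aux}(a), $|G(h)|$ is either $O(N^{0.31})$ or $\gtrsim N^{0.53}$. As $E_1\asymp N^{0.51}$, the monomial is not slow. This proves the second assertion of (b).

By the second paragraph, $m$ is transversal unless $h=\sum_lm_lh_l$. In that case $\sum_lm_l=1$. So either $\sum_l|m_l|\ge3$, and there are at least nine auxiliary legs, or $h=h_l$. In the last case $|\Delta(m)|=|\Delta(m+d_l)|\ge N^{-1/2}$ by \eqref{eq:six}.
\end{proof}

\section{Filtered normal form}\label{sec:nf}
As in \cite{SW,Xie}, we remove only selected interactions and control the others by a weight. The weight is constant on clusters of near-resonant frequencies, an idea of Bourgain \cite{BourgainLinear}.

Join distinct points $k,k'\in Y$ by an edge if
\begin{equation}\label{eq:edge}
 k'=k+k_*+(P,0),\qquad |P|\le N^{0.31},\qquad \bigl||k'|^2-|k|^2-|k_*|^2\bigr|\le N^{0.62},
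\end{equation}
where $k_*$ is zero or an active frequency.

\begin{lemma}[Conserved weight]\label{lem:weight}
There is a weight $W$, constant on the components of this graph, with
\[
 W(k)\asymp\max\bigl\{1,\ \min(|k|^2/N^2,N^{1.2}),\ |k|/N\bigr\}.
\]
\end{lemma}
Put $\|\zeta\|^2=\sum W(k)^{2s}|\zeta_k|^2$. Then $\|\zeta\|_{h^s}\lesssim N^s\|\zeta\|$ and $\|\zeta\|_{\ell^1}\lesssim N\|\zeta\|$. For fixed $N$ this norm is equivalent to that of $h^s$. Every estimate below also holds with $W^4$ in place of $W^{2s}$. We write $\zeta_v$ for $\zeta_{k_v}$.

\begin{lemma}[Coupling coefficients]\label{lem:coef}
In $H$, the coefficient of $\zeta_{v_1}\zeta_{v_2}\bar\zeta_{v_3}\bar\zeta_{a_l}\bar\zeta_{c_l}\zeta_{b_l}$ is $O(|a_lA_lB_l|^{-1})$ as an analytic function of $(I,\theta)$. Its harmonic $e^{i(\theta_l-\theta_0)}$ has modulus $\asymp|a_lA_lB_l|^{-1}\gg N^{-0.9}$.
\end{lemma}
These lemmas are proved in Appendices~\ref{app:weight} and~\ref{app:axial}. Let $\cI$ denote the actions on $S$ together with the auxiliary actions.

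\begin{proposition}[Exact partial normal form]\label{prop:nf}
On the domain $|I-I^1|\le N^{-0.85}$, $\|\zeta\|\le N^{-s/4}$, there is a symplectic change of variables that moves $\zeta$ by $o(1)\|w\|$ and $(I,\theta)$ by $O(N^{C_0}\|w\|^2)$. It transforms $H$ into
\begin{equation}\label{eq:nf}
 H_{\rm ax}+\sum_{y_v\ne0}\omega_v(\cI)|\zeta_v|^2+2\operatorname{Re}\sum_l\Gamma_l\zeta_{v_1}\zeta_{v_2}\bar\zeta_{v_3}+\mathcal S+\mathcal R+\mathcal R'.
\end{equation}
All terms after $H_{\rm ax}$ vanish to second order at $w=0$, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $\omega_v=|k_v|^2+O(N^{-0.95})$ and $\Gamma_l=C_l(\cI)e^{i(\theta_l-\theta_0)}\bar\zeta_{a_l}\bar\zeta_{c_l}\zeta_{b_l}$. Here $|C_l(\cI)|=(1+o(1))C_l^*$ for numbers $N^{-0.9}\le C_l^*\le1$.
\item Each monomial of $\mathcal S$ has at most one active leg and exactly two passive legs $\zeta_k\bar\zeta_{k'}$, with $W(k)=W(k')$.
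\item Each monomial of $\mathcal R$ contains four active legs, or two active and two passive legs, or three passive legs, or one active, two passive and nine auxiliary legs.
\item The vector field of $\mathcal R'$ is $O(N^{-4s}\|w\|)$.
\end{enumerate}
Apart from $H_{\rm ax}$, $\mathcal R'$ and the kinetic terms $|k|^2|\zeta_k|^2$, the degrees are at most $20$, and the coefficients and their first derivatives in $(I,\theta)$ are $O(N^{C_0})$.
\end{proposition}
\begin{proof}
Measure a Hamiltonian by
\[
 \sum_{d}r^d\sum_{n\in\Z^S}e^{r|n|}\sup|F_{d,n}| .
\]
Here $F_{d,n}$ is the symmetric tensor of degree $d$ and harmonic $n$, the supremum is over its entries and over complex $I$ near the cube, and $r>0$ is small. The norm of $H$ minus its quadratic kinetic part is bounded independently of $N$. In a Poisson bracket, momentum determines the contracted frequency, so the usual Cauchy estimates hold. Young's inequality and $W(\sum_{i\le d}\pm k_i)\lesssim d^2\max W(k_i)$ give the corresponding bounds for vector fields.

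All generators will have at least two transverse legs. Hence $H_{\rm ax}$ does not change, and all other terms keep two transverse legs. At each step we move into $\mathcal R'$ the harmonics with $|n|>\log^2N$ and the terms of norm $O(N^{-5s})$, including the tails of the Lie series.

\emph{First step: phases above $N^{0.95}$.} Removing the monomials with $|\Omega|>N^{0.95}$ by a Lie transform replaces them by terms smaller by a factor $O(N^{-0.95})$. After finitely many repetitions none is left outside $\mathcal R'$. The other coefficients have changed by $O(N^{-0.95})$.

We record three facts about monomials outside $H_{\rm ax}$, of bounded degree and with $\Omega=O(N^{0.95})$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.4em]
\item A quadratic monomial with a leg satisfying $|k_x|\ge N^{0.97}$ is a multiple of $|\zeta_k|^2$.
\item A monomial with two active legs and no passive leg is a multiple of some $|\zeta_v|^2$.
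\item A monomial with exactly one passive leg has at least two active legs.
\end{enumerate}
To see this, note that two transverse legs alone must have opposite conjugations and lie in the same row. Their frequencies differ by an integer $O(N^{0.31})$. A nonzero difference gives $|\Omega|\gtrsim N^{0.97}$ in (1), and $|\Omega|\gtrsim N$ if a leg is active.

Apart from the kinetic terms, the monomials in (1) and (2) are absent from $H$, because $V$ has mean zero. Their coefficients are now $O(N^{-0.95})$.

\emph{Second step: phases above $N^{0.1}$.} Remove these in the same way. All phases stay $O(N^{0.95})$, so (1)--(3) continue to apply. The coefficients in (1) do not change. By (3), contraction of a passive leg cannot produce a monomial with at most three active legs and no passive leg. Thus the coefficients in (2) stay $O(N^{-0.95})$.

A bracket with $H_{\rm ax}$ preserves the exponent of the generator. Any other bracket that produces three active legs and no passive leg involves a term from (2). Hence the coefficients in Lemma~\ref{lem:coef} change by $O(N^{-0.95})$, and its conclusions persist.

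\emph{Third step: small divisors.} Restrict $I$ to the complex ball of radius $N^{-0.8}$ about $I^1$. From now on all phases are $O(N^{0.1})$.

By Lemma~\ref{lem:gap}(a), applied to monomials without legs, we can remove the dependence on $\theta$ from the terms in (1). The generator is $\sum\phi_k(I,\theta)|\zeta_k|^2$ with $\phi_k=O(N^{-1/4})$. It multiplies the coefficients in Lemma~\ref{lem:coef} by $1+O(N^{-1/4})$. Every mode with $|k_x|\ge N^{0.97}$ now has the frequency $|k|^2+O(N^{-0.95})$, a function of $I$ alone.

For $d=3,\dots,20$ in turn, remove the monomials of degree $d$ and of type I or II that satisfy $|\Delta(m)|\ge N^{-0.7}$ at $I^1$. By Lemma~\ref{lem:gap}, they have no transverse leg with $|k_x|<N^{0.97}$. The nondiagonal quadratic terms involve only such legs. So their brackets with the generator arise only through $(I,\theta)$ and have degree $d+2$. The homological equation is therefore diagonal, with divisors $\Delta(m)+O(N^{-0.95})$.

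These eighteen transformations cost a factor $N^{C_0}$ with $C_0$ absolute. For $s\ge s_0$ they are defined on the stated domain, and the terms of degree above $20$ satisfy (iv). They do not change the coefficient of degree six and exponent $d_l$. Indeed, a slow term from (2) of degree above two has auxiliary exponent zero by Lemma~\ref{lem:aux}(a), so it contains an auxiliary action as a factor.

The remaining monomials of type I have exponent $0$ or $\pm d_l$. They give the two sums in \eqref{eq:nf}. Cauchy's estimate shows that $C_l$ varies by a factor $1+o(1)$ on the stated domain. The monomials with passive part $\zeta_k\bar\zeta_{k'}$ and at most one active leg have $k=k'$ or satisfy \eqref{eq:edge}, up to exchanging $k$ and $k'$. They form $\mathcal S$. By Lemma~\ref{lem:gap}(b), all others satisfy (iii).
\end{proof}

\section{Transfer to the exact solution}\label{sec:transfer}
\subsection{Exact resonance and rescaling}
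For a constant $\rho_0>0$ to be chosen, put
\[
 \rho=\rho_0N^{-s},\qquad \lambda=\rho N^{-0.9s-3},\qquad \eta=N^{-1.95s}.
\]
These are the active amplitude, the rate of the transfer and the permitted error.

Give the three auxiliary modes of the $l$th triad the amplitude $\mu_l$ defined by $C_l^*\mu_l^3\rho=g_l\lambda$. Then
\[
 N^{-0.3s-1}\lesssim\mu_l\lesssim N^{-0.3s-0.7},
\]
so their $H^s$ norms tend to zero. For a root $v$ write $\omega_v=\omega_{k_v}$. The exact resonance conditions are
\begin{equation}\label{eq:tune}
 \omega_{v_1}+\omega_{v_2}-\omega_{v_3}=\omega_l-\omega_0+\omega_{a_l}+\omega_{c_l}-\omega_{b_l}.
\end{equation}
They differ from $\Delta(d_l)=0$ by continuous functions of size $O(N^{-0.95})$. By Brouwer's theorem they hold after a change of $\nu$ of that size. Let $\cI^*$ be the resulting actions. Let $\cT$ be the axial torus with actions $\cI^*$ and with root amplitudes $\rho X_v^\infty$.

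Along a solution of \eqref{eq:nf} write
\[
 \zeta_v=\rho e^{-i\varphi_v}X_v,\qquad \tau=\lambda t .
\]
For the roots, the vertices $\vp_j^\pm$ and $\vc_0^+$, let $\dot\varphi_v$ be $\omega_v$ evaluated at the current actions. Each triad then determines one further phase by
\[
 \varphi_{v_1}+\varphi_{v_2}-\varphi_{v_3}=\arg\Gamma_l-\pi/2 .
\]
Let $e$ be the passive part of $\zeta$, and put
\[
 Z=\bigl(X-X^\infty,\ e/\eta,\ (\cI-\cI^*)/\eta\bigr).
\]
We measure $e$ by $\|\cdot\|$ and the other components by Euclidean norms. The set $Z=0$ is $\cT$.

\begin{lemma}[Reduced equations]\label{lem:reduced}
While $|Z|$ is bounded independently of $N$,
\begin{equation}\label{eq:reduced}
 \frac{dX}{d\tau}=F(X)+o(1)|Z|,\qquad
 \Bigl|\frac d{d\tau}\frac{\|e\|}\eta\Bigr|+\Bigl|\frac d{d\tau}\frac{\cI}\eta\Bigr|=o(1)|Z| .
\end{equation}
The angular velocities of the modes in $S$ and of the auxiliary modes differ from their values on $\cT$ by $O(N^{C_0}\eta|Z|)$.
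\end{lemma}
\begin{proof}
The flows of $H_{\rm ax}$ and $\mathcal S$ conserve $\|e\|$. Each term after $H_{\rm ax}$ retains a transverse leg after one differentiation, and this supplies a factor $|Z|$. Put $\mu=N^{-0.3s}$. Up to the factor $N^{C_0}|Z|$, Proposition~\ref{prop:nf} gives the following bounds in the time $t$.
\begin{center}
\begin{tabular}{lll}
\toprule
Quantity & Bound & Required scale\\
\midrule
$d\|e\|/dt$ & $\rho^4+\rho^2\eta+\eta^2+\mu^9\rho\eta$ & $\lambda\eta$\\
$d\cI/dt$ & $\mu^3\rho^3+\rho^4+\eta^2$ & $\lambda\eta$\\
$d\zeta_v/dt$ from $\mathcal S,\mathcal R,\mathcal R'$ & $\rho^3+\eta^2$ & $\lambda\rho$\\
Errors in angular velocities & $\eta+\rho^2+\mu^{-2}(\mu^3\rho^3+\rho^4+\eta^2)$ & $\lambda$\\
\bottomrule
\end{tabular}
\end{center}
In each row the ratio of the bound to the required scale is $O(N^{3-0.05s})$. This absorbs $N^{C_0}$ for $s\ge s_0$.

By \eqref{eq:tune} and the last row, $\dot\varphi_v-\omega_v=o(\lambda)$ for every transverse vertex. For the roots this difference is zero. Finally $\rho|\Gamma_l|=(1+o(1))g_l\lambda$. With our choice of phases, the terms containing $\Gamma_l$ give \eqref{eq:model}.
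\end{proof}

\subsection{Construction of one transfer}
\begin{proof}[Proof of Proposition~\ref{prop:one}]
The real-linear map $DF(X^\infty)$ is symmetric. Let $\Pi$ be the orthogonal projection on its negative eigenspaces, and let all its negative eigenvalues be at most $-4\kappa_0<0$. Put $Z_-=\Pi(X-X^\infty)$, and let $Z_+$ consist of the other components of $Z$.

\emph{The half-line.} Fix $r>0$ small. For large $N$, \eqref{eq:reduced} gives, in the cone $|Z_+|\le|Z_-|\le r$,
\[
 \frac d{d\tau}|Z_-|\le-3\kappa_0|Z_-|,\qquad \frac d{d\tau}|Z_+|\ge-\kappa_0|Z_-| .
\]
So a backward orbit can leave the cone only through $|Z_-|=r$.

Choose $\tau_0$ so large that $X^*(\tau_0)$ lies on the local stable manifold of $X^\infty$, at distance less than $r$ from it. For $T>\tau_0$, solve the equation backward from $\tau=T$, with $Z_+(T)=0$ and $Z_-(T)=z$. Prescribe the angles on $S$ at time $T$ to be $\theta^0+\omega T/\lambda$, where $\theta^0$ are angles of $q_0$ and $\omega$ are the frequencies on $\cT$. Fix the other phases at time $T$ in any way consistent with their definition.

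For $\tau\in[\tau_0,T]$, consider $z\mapsto Z_-(\tau)$ on the open set of those $z$ whose orbits satisfy $|Z_-|<r$ on $[\tau,T]$. Since $|Z_-|$ is monotone, these maps form a proper homotopy into the open ball of radius $r$. At $\tau=T$ the map is the identity. By invariance of the degree, some $z$ gives
\[
 Z_-(\tau_0)=\Pi(X^*(\tau_0)-X^\infty).
\]
For fixed $N$, the values of these solutions at $\tau_0$ are bounded in $H^s$. Let $T\to\infty$ along a subsequence on which they converge in $H^{s-1}$ and the phases converge. By continuity of the flow and Fatou's lemma, the limit is an $H^s$ solution $U$ with the same $Z_-(\tau_0)$ and
\begin{equation}\label{eq:decay}
 |Z(\tau)|\le2re^{-3\kappa_0(\tau-\tau_0)}\qquad(\tau\ge\tau_0).
\end{equation}

Now let $N\to\infty$. By \eqref{eq:reduced} and \eqref{eq:decay}, every limit of $X$ is an orbit of the model system on its local stable manifold. It has the same stable coordinate as $X^*$, so it equals $X^*$. Gronwall's inequality and \eqref{eq:reduced} extend the convergence to $[0,\tau_0]$ and keep $|Z|$ bounded there. The angles on $S$ at time zero differ from $\theta^0$ by $O(N^{C_0}\eta/\lambda)=o(1)$.

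\emph{Proof of \textup{(i)} and \textup{(ii)}.} Put $\kappa=\kappa_0\lambda$. By \eqref{eq:decay} and Lemma~\ref{lem:reduced}, the angles have asymptotic phases. Hence $U$ converges at the stated rate to an orbit $Q$ on $\cT$.

Choose $\rho_0$ so that $\rho_0|\vr_0|^sX^\infty_{\vr_0}=C_s'K$, with $C_s'$ large. The equivalence $\|\Psi(z)\|_{H^s}\asymp_s\|z\|_{h^s}$ then gives $\|q\|_{H^s}>K$ on $\cT$.

At time zero, the active modes have $h^s$ norm at most $C_sC_s'KJ^{-2}+o(1)$, by \eqref{eq:gain}. The auxiliary modes, the passive modes and the change of variables contribute $o(1)$. The continuity of $\Psi$ at $\Psi^{-1}(q_0)$ does not depend on our choices. So $\|U(0)-q_0\|_{H^s}\le\epsilon$ if $J$ is large, $I^0$ is close to the actions of $\cT_0$, and $N$ is large. Finally $\|\zeta(t)\|_{h^2}=o(1)$ uniformly for $t\ge0$, which gives the rest of (i).

\emph{Proof of \textup{(iii)}.} At an axial function, the linearized equation splits into its axial and transverse parts. First let $q(t)$ be an orbit on $\cT$. In Birkhoff coordinates, the axial propagator grows at most linearly.

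For the transverse part, use the differential of the normal form and the transverse components of $(X,e/\eta)$. By the proof of Lemma~\ref{lem:reduced}, the generator is a direct sum plus an operator of norm $o(\lambda)$. The first summand is a block of $\lambda DF(X^\infty)$. The second comes from $\mathcal S$ and has an isometric propagator. This holds for both weights $W^4$ and $W^{2s}$.

Solve the inhomogeneous equation forward from $t_*$ on the range of $\Pi$, and backward from infinity on all other components. The exponents $-\kappa$ and $-2\kappa$ lie in the gap $(-4\kappa,0)$. So the transverse solution operator has norm $O(1/\lambda)$ for both weighted norms, and a Neumann series absorbs the term $o(\lambda)$.

Now fix $N$. The changes of frame just used are smooth functions of the angles on $\cT$, composed with uniform rotations of finitely many coordinates. Along a curve as in (iii), they therefore give a system of the same form, up to a bounded operator of norm $O_N(\eta_0)$. For small $\eta_0$ a second Neumann series finishes the proof.
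\end{proof}

\subsection{Stability of a transfer}
\begin{lemma}[Joining]\label{lem:join}
In Proposition~\ref{prop:one}, let $s$ be an integer. There are $\eta_1,C>0$ with the following property. Let $B$ be a solution with frequencies in $Y$ such that
\[
 \|B(0)-Q(0)\|_{H^s}\le\eta_1,\qquad \sup_{t\ge0}\dist_{H^2}(B(t),\cT)\le\eta_1 .
\]
Then there is a solution $B'$ with frequencies in $Y$ such that, for $t\ge0$,
\[
 \|B'(0)-q_0\|_{H^s}\le2\epsilon,\quad \dist_{H^2}(B'(t),\cT_0)\le2\epsilon,\quad \|B'(t)-B(t)\|_{H^2}\le Ce^{-\kappa t}.
\]
\end{lemma}
\begin{proof}
Let $q(t)\in\cT$ have the Birkhoff angles of the axial part of $B(t)$. That part solves the axial equation with an error $O(\eta_1^2)$ in $H^2$. So (iii) applies to $q(t)$, and $\|B-q\|_{H^2}=O(\eta_1)$.

Put $v_0=U-Q$ and seek $B'=B+v_0+v$ on $[t_*,\infty)$. The equation for $v$ is the one in (iii), with
\begin{align*}
 f={}&\bigl[\cN(B+v_0+v)-\cN(B+v_0)-D\cN(q)v\bigr]\\
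 &+\bigl[\cN(B+v_0)-\cN(B)-\cN(Q+v_0)+\cN(Q)\bigr].
\end{align*}
Work in the unit ball for the sum of the two norms in (iii). By the tame product estimate and \eqref{eq:poly}, the first bracket has Lipschitz constant
\[
 O\bigl(\eta_1+(1+t_*)^Ce^{-\kappa t_*}\bigr).
\]
Here the polynomially growing $H^s$ norm of $B$ multiplies only the $H^2$ norm of the increment, which decays at the faster rate. Fix $t_*$ large.

The second bracket is $O((1+t)^Ce^{-3\kappa t})$ in $H^s$. As $\eta_1\to0$, it tends to zero on bounded time intervals, uniformly in $B$. Hence its weighted norm tends to zero. The contraction principle gives a solution $v$ whose norm tends to zero with $\eta_1$.

In particular $B'(t_*)\to U(t_*)$ in $H^s$. Continue $B'$ backward to time zero. Continuity of the flow and (i) give the conclusions on $[0,t_*]$. For $t\ge t_*$ they follow from the decay of $v_0+v$ and the distance between $\cT$ and $\cT_0$.
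\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $Y_0=\Lambda$ and the given axial torus $\cT_0$, for instance $\{0\}$. Let $Q_0$ be the orbit of the given point. For $i\ge1$, apply Proposition~\ref{prop:one} to $Y_{i-1}$, $\cT_{i-1}$ and $Q_{i-1}(0)$, with $K=i$ and tolerance $\epsilon_i$. This gives $Y_i$, $\cT_i$, $Q_i$ and $\kappa_i$.

We choose the tolerances successively, with $2\epsilon_1\le\epsilon$ and with $2\epsilon_{i+1}$ below the constant $\eta_1$ of step $i$. Since $\cT_i$ is compact, some finite Fourier projection has $H^s$ norm above $i$ on all of $\cT_i$. We may therefore also require
\begin{equation}\label{eq:large}
 \dist_{H^2}(f,\cT_i)\le3\epsilon_{i+1}\quad\Longrightarrow\quad\|f\|_{H^s}\ge i .
\end{equation}

For each $j$ set $B_{j,j}=Q_j$. For $i=j,\dots,1$, let $B_{i-1,j}$ be the solution obtained from $B_{i,j}$ by Lemma~\ref{lem:join} at step $i$. The conclusions at step $i$ are the hypotheses at step $i-1$, because $Y_i\subset Y_{i-1}$. The solution $u_j=B_{0,j}$ satisfies $\|u_j(0)-Q_0(0)\|_{H^s}\le\epsilon$ and
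\[
 \dist_{H^2}(u_j(t),\cT_i)\le2\epsilon_{i+1}+\sum_{i'\le i}C_{i'}e^{-\kappa_{i'}t}\qquad(i\le j,\ t\ge0).
\]
The constants do not depend on $j$.

A subsequence of $u_j(0)$ converges weakly in $H^s$ and strongly in $H^2$. The solution $u$ with the limiting datum belongs to $C(\R;H^s)$ and satisfies the same bounds for every $i$. By \eqref{eq:large}, $\|u(t)\|_{H^s}\ge i$ for all sufficiently large $t$.
\end{proof}

\section{Scope of the result}\label{sec:scope}
The construction rests on one comparison of scales. A phase of size about $N^{1/2}$ can be cancelled by three modes of frequency about $N^{1/4}$. If these are small in $H^s$, they give a coupling of about $N^{-3s/4}$, up to a fixed power of $N$. This exceeds the active amplitude $N^{-s}$, so the chosen interaction is faster than the nonlinear detuning. The fixed powers of $N$ are the reason for $s\ge s_0$. We do not obtain the range $1<s<s_0$, a rate of growth, or $C^\infty$ data.

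The set $\mathcal G$ comes from a density argument. We do not decide whether a given torus belongs to it, and the theorem makes no assertion about the null set of rectangular tori studied in \cite{SW,Xie}.

Our data are specially prepared at infinitely many frequency scales. The theorem is therefore consistent with the stability of most small data in \cite{BC}. It does not decide whether a trigonometric polynomial can generate an infinite cascade.

\appendix
\section{The model system and its geometry}\label{app:model}
\begin{proof}[Proof of Lemma~\ref{lem:model}]
We use real amplitudes and denote each by the name of its vertex. Put $m=J^{-4}$. Give the triads $(\vp_j,\vi_j;\vr_j)$ the coupling $1$, the triads $(\vc_j,\vp_j;\vc_{j-1})$ the coupling $\sqrt{j(J+1-j)}$, and the first triad a coupling $g>0$ that is small in terms of $J$. The middle couplings are those of the perfect transfer chain of \cite{CDEL}.

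Let $z$ consist of $\vr_0$ and all $\vc_j^\pm$. If $z=0$, the remaining equations have the solution
\begin{equation}\label{eq:pulse}
 \vr_j=\tanh\tau,\qquad \vp_j=\vi_j=\operatorname{sech}\tau .
\end{equation}
Let $y$ be the deviation from \eqref{eq:pulse}, with norm $\|y\|=\sup_{\tau\ge0}e^{\tau/2}|y(\tau)|_\infty$. We work in the ball $\|y\|\le J^{-3}$.

For given $y$, the equation for $z$ is the first triad plus an antisymmetric linear term of norm $O(Je^{-\tau/2})$. It conserves $2\vr_0^2+\sum(\vc_j^\pm)^2$. The first triad alone has the solution $z^0$ given by
\[
 \vr_0=m\tanh(gm\tau),\qquad \vc_0^\pm=m\operatorname{sech}(gm\tau),\qquad \vc_j^\pm=0\quad(j\ge1).
\]
Backward integration from infinity and the energy inequality give a unique solution with $|z-z^0|\le CJme^{-\tau/2}$. It satisfies $|z|\le2m$. In the norm $\sup_\tau e^{\tau/2}|\cdot|$, its Lipschitz constant in $y$ is $O(Jm)$.

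The forcing of $\vp_j$ by $z$ is a multiple of $\vc_{j-1}\vc_j$. Its weighted norm and its Lipschitz constant in $y$ are therefore $O(J^2m^2)=O(J^{-6})$. The linearization at \eqref{eq:pulse} consists of identical $3\times3$ blocks, which converge to a matrix with eigenvalues $0,\pm1$. So it has a right inverse in our weighted norm, bounded independently of $J$. The contraction principle gives $y$, and hence $X^*$. This solution converges exponentially, with $X^\infty_{\vr_0}=m$ and $X^\infty_{\vr_j}=1$ for $j\ge1$.

For $y=0$ and $g=0$, the chain has the explicit solution
\[
 \vc_j=m\binom Jj^{1/2}\tanh^{J-j}\tau\,\operatorname{sech}^j\tau .
\]
It tends to $m$ on $\vc_0$ at infinity and is supported on $\vc_J$ at $\tau=0$. Add its difference from its limit to $z^0$. The result solves the equation for $z$ up to $O((Jm\|y\|+C_Jg)e^{-\tau/2})$. For small $g$, the energy inequality shows that the part of $z(0)$ outside $\vc_J^\pm$ is $O(J^{-2}m)$.

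Near the reference angles we have $|\vc_j|\le|\vr_0|=1$. The vectors $\vc_J$ and $\vp_j,\vi_j,\vr_j$, $j\ge1$, have length $O(J^{-1/3})$. The left side of \eqref{eq:gain} is thus $O_s(J^{-2}m+J^{1/2-s/3})$, which is $O_s(J^{-2}m)$ for $s\ge20$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gp}]
The vertices are rational functions of the slopes $\tan\vartheta$, and there are finitely many conditions. It suffices to show that none fails identically.

Call $\vc_j,\vp_j,\vi_j,\vr_j$, with a fixed sign, a \emph{generation}. As $\vartheta_j$ varies, $\vp_j$ runs over the circle with diameter $\vc_{j-1}$, and $\vr_j$ has a simple pole at $\vartheta_j=0$. Looking at the last generation in a linear relation, we see that the abscissas of $\vc_0^\pm,\vp_j^\pm,\vr_j^\pm$ are linearly independent functions. These vertices form a basis of $\Z^\V$ modulo the triads. This proves (a) and shows that each $\gamma_l$ is nonconstant. The $\xi_l$ are independent in the same way: in each generation one has a pole and the other is nonconstant in $\vartheta_j$. This proves (d).

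For (b), the function $\mathsf F(m)=|\sum m_vv|^2-\sum m_v|v|^2$ depends only on $m$ modulo the triads. Suppose it vanishes identically. In the basis above write $m=m'+ae_{\vp_j}+be_{\vr_j}$, where $j$ is the last generation that occurs in one branch. Put $v'=\sum m'_vv$. Since $\vr_j\cdot\vp_j=|\vp_j|^2$,
\[
 \mathsf F(m)=(b^2-b)|\vr_j|^2+2b\,\vr_j\cdot v'+(a^2-a+2ab)|\vp_j|^2+2a\,\vp_j\cdot v'+\mathsf F(m').
\]
The pole gives $b\in\{0,1\}$. If $b=1$, it also gives $x_{v'}\equiv0$, so $m'=0$ and $a\in\{0,-1\}$. Then $m$ represents $\vr_j$ or $\vi_j$.

If $b=0$, use $|\vp_j|^2=\vp_j\cdot\vc_{j-1}$. An affine function that vanishes on a circle is zero, so $2v'=(1-a)\vc_{j-1}$ and $\mathsf F(m')=0$. Hence $m'$ represents $0$ or $\vc_{j-1}$, and $m$ represents $\vp_j$ or $\vc_j$.

If no generation occurs, then $m=ae_{\vc_0^+}+be_{\vc_0^-}$ and $\mathsf F=(a^2-a)\cos^2\vartheta_0+(b^2-b)\sin^2\vartheta_0$. So $a,b\in\{0,1\}$, which proves (b).

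For (c), let $\pi(v)$ be the product of the coordinates of $v$ in the orthonormal frame along $v_1,v_2$. Equality in (c) means $\pi(v)=\pi(v_3)$. Suppose this holds identically for a triad of generation $j$. We have $\pi=0$ at $\vc_j,\vp_j,\vi_j$, and the ratio $\pi(\vr_j)/\pi(\vc_{j-1})$ has a pole. So if $v$ belongs to this generation, then $v=v_3$.

Otherwise set $\vartheta_j=\vartheta_{j-1}$. Then $\pi(v_3)=0$, so $v$ is parallel or perpendicular to $\vc_{j-1}$. Modulo $\pi/2$, every vertex has direction $0$ or one of the independent angles. Thus $v$ has direction $\vartheta_{j-1}$ modulo $\pi/2$, and $v=t\vc_{j-1}$ or $v=t\vc_{j-1}^\perp$ with $t$ independent of $\vartheta_j$. Accordingly $\pi(v)=t^2\pi(\vc_{j-1})$ or $\pi(v)=-t^2\pi(\vc_{j-1})$. This forces $v_3=\vc_{j-1}$ and $v=\pm v_3$, and independence of the abscissas excludes the minus sign.

For the first triad, we may assume by symmetry that $v$ lies in the plus branch. Setting $\vartheta_0=0$ shows in the same way that $v=t\vr_0$ is a root. Then $t^2\equiv1$, which the pole excludes unless $v=\vr_0$.
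\end{proof}

\section{Expansions of the Birkhoff map}\label{app:axial}
Functions of $(\theta,x)$ are measured in a Wiener norm with exponential weights, uniformly for complex $I$ near the given point. We shrink the domains finitely many times. Put $\mathcal D=i\sum_S\omega_j\partial_{\theta_j}$. The Taylor coefficients of $\Psi$ in the variables outside $S$ are bounded in this norm, after their spatial oscillation is factored out.

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
For $j\notin S$ write $\partial_{z_j}\Psi=e^{ijx}f_j$ and $\partial_{\bar z_j}\Psi=e^{-ijx}\bar g_j$ on the torus. The linearized equation reads
\begin{align*}
 (\chi_j+\mathcal D+2ij\partial_x+\partial_x^2)f_j&=Vf_j+q^2g_j,\\
 (-2j^2-\chi_j-\mathcal D+2ij\partial_x+\partial_x^2)g_j&=Vg_j+\bar q^2f_j .
\end{align*}
The second equation gives $g_j=-\bar q^2f_j/(2j^2)+O(|j|^{-3})$.

Let $f_j^0(\theta)$ be the spatial mean of $f_j$, and let $\psi_j$ be its full mean, so that $|\psi_j-1|\le1/2$. Put $\phi_1=(2i)^{-1}\partial_x^{-1}V$. The first equation gives $f_j=f_j^0(1+\phi_1/j)+O(j^{-2})$. Since $\int V\,dx=\int V\phi_1\,dx=0$, its spatial mean gives $(\chi_j+\mathcal D)f_j^0=O(j^{-2})$. Averaging in $\theta$ yields $\chi_j=O(j^{-2})$, and so $\mathcal Df_j^0=O(j^{-2})$.

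The last bound holds on a complex polydisc in the coordinates $\omega$. By the maximum principle we may divide the harmonic $n\ne0$ by $n\cdot\omega$, with a uniform bound on a smaller polydisc. Hence $f_j^0=\psi_j+O(j^{-2})$ and
\begin{equation}\label{eq:fj}
 f_j=\psi_j(1+\phi_1/j)+O(j^{-2}).
\end{equation}
One more iteration gives $f_j-f_j^0=\psi_j(\phi_1/j+\phi_2/j^2)+O(|j|^{-3})$, where
\[
 2i\partial_x\phi_2=V\phi_1-\partial_x^2\phi_1-\mathcal D\phi_1 .
\]
Write $\langle\cdot\rangle$ for the mean in $(\theta,x)$. Integration by parts gives $\langle V\phi_2\rangle=\langle V^2\rangle/4$. The mean of the first equation now proves the lemma, with
\[
 \cK=\tfrac14\langle V^2\rangle-\tfrac12\langle|q|^4\rangle=\tfrac12\langle|q|^4\rangle-\Bigl(\sum I_j\Bigr)^2=-\tfrac12\sum I_j^2+O(|I|^3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coef}]
Drop the index $l$. Let $m$ have entries $0,\pm1$, supported on $a,b,c$ and, if $v_3$ is a root, on $k_3$. Write the corresponding multilinear Taylor coefficient of $\Psi$ as $e^{iP(m)x}F_m$. The axial equation gives
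\[
 \Bigl(G(m)+\sum m_j\chi_j+\mathcal D+2iP(m)\partial_x+\partial_x^2\Bigr)F_m=VF_m+q^2\bar F_{-m}+\mathcal P_m .
\]
Here $\mathcal P_m$ collects the cubic products of lower coefficients. The mass, being a sum of actions, contributes nothing to it.

If $|m|_1\ge2$ and $m$ is auxiliary, then $|G(m)|\ge N^{0.53}$ by Lemma~\ref{lem:aux}(a), while $P(m)=O(N^{0.3})$. If $|m|_1\ge2$ and $m$ involves $k_3$, then $|G(m)|\gtrsim N^{1.27}$, while $P(m)=O(N)$. In both cases iteration gives $F_m=O(1/|G(m)|)$.

Take $m=e_a+e_c-e_b$. Then $G(m)=-2AB$, $|P(m)|\asymp|a|$ and $\mathcal P_m=2f_af_c\bar f_b+O(N^{-0.53})$. By \eqref{eq:fj}, $\partial_xF_m=O(|aAB|^{-1})$. Since $|b|,|c|\gg|a|$, we obtain
\[
 F_m=-\frac{\psi_a\psi_c\bar\psi_b}{AB}\Bigl(1+\frac{\phi_1}a+o(|a|^{-1})\Bigr).
\]

If $v_3$ is transverse, the coefficient in the lemma is the conjugate of the spatial Fourier coefficient of $2F_m$ at $l$. If $v_3$ is a root, it comes from $\frac12\int w^2\overline{\Psi^2}$, and $2F_m$ is replaced by $2\psi_{k_3}F_m+O(N^{-1})$. As $l\ne0$, the constant term in $F_m$ does not contribute. Both assertions follow from $V_l\neq0$.
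\end{proof}

\section{The conserved weight}\label{app:weight}
\begin{proof}[Proof of Lemma~\ref{lem:weight}]
The stated expression is constant for $N^{1.6}\le|k|\le N^{2.2}$. Elsewhere it varies by a bounded factor over distances $O(N)$. So it suffices to show that the components of the subgraphs induced on
\[
 C_1N\le|k|\le2N^{1.6}\qquad\text{and}\qquad|k|\ge N^{2.1}
\]
have diameter $O(N)$, for a large constant $C_1$. We then let $W$ be the infimum of the expression on each component of the whole graph.

Every step $d=k'-k$ satisfies $|d|=O(N)$ and $|k\cdot d|\lesssim N|d|$. It is horizontal, or equal to $\pm Nv+O(N^{0.31})$ with $y_v\ne0$. For large $C_1$, all steps in a component of either subgraph are therefore horizontal, or all belong to vertices $v$ on a single nonhorizontal line through the origin. In the horizontal case $k_y$ is constant and $k_x=O(N)$, as required.

Consider the other case in the first region. There $|k_x|\gtrsim N$. Orient each edge as in \eqref{eq:edge}, with $k_*=k_v$. Its tail satisfies $k\cdot v=o(N)$, and its head satisfies $k'\cdot v=N|v|^2+o(N)$. So no head is a tail, and a head determines $v$. Two tails with the same head differ by a horizontal integer $O(N^{0.31})$, and their squared lengths differ by $O(N^{0.62})$. They therefore coincide. The component is a star, of diameter $O(N)$.

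In the second region, consecutive steps satisfy $|d\wedge d'|\lesssim N^3/|k|=o(R)$. Since $d\wedge d'\in R\Z$, they are parallel. The component lies on a line, and $|k\cdot d|\lesssim N|d|$ bounds its length by $O(N)$.
\end{proof}

\end{document}
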